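\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\poly}{poly}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\by}{\mathbf{y}}

\title{The Complexity of Bound Entanglement: Deciding Distillability is NP-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
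\maketitle

\begin{abstract}
\emph{Entanglement distillation} turns many copies of a noisy bipartite state into nearly perfect Bell pairs by local operations and classical communication. The \emph{distillability problem} asks for which states this is possible. For almost thirty years, the partial transpose test was a candidate for a complete and efficient answer. That test was recently shown to be incomplete, which left open whether some other efficient criterion exists.

This paper shows that none exists unless P $=$ NP. Given the density matrix of a state on $\CC^d\otimes\CC^d$, it is NP-hard to distinguish between two extremes: (1) the state is distillable from one copy and has distillable entanglement at least $1/\poly(d)$; (2) the state has zero distillable entanglement, and even zero distillable secret key. The hardness survives perturbations of size $1/\poly(d)$. Consequently, neither rate can be approximated within any factor in polynomial time unless P $=$ NP, and it is NP-hard to decide whether a quantum channel has positive two-way quantum or secret-key capacity. Our main tool is a new sufficient condition for zero key. Its central inequality needs to hold only on product vectors for a single copy, and yet it controls every number of copies.
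\end{abstract}

\section{Introduction}
Entanglement shared over a distance is always noisy. Before two parties, Alice and Bob, can use it for teleportation or cryptography, they have to purify it using local operations and classical communication (LOCC) \cite{BBPSSW,BDSW}. A state is \emph{distillable} if they can obtain Bell pairs from it at a positive rate. Some entangled states are not distillable, and these are called \emph{bound entangled} \cite{HHH}. Given a description of a source, can we tell whether it is useful?

A state with a positive partial transpose (PPT) is never distillable \cite{HHH}. If every other (NPT) state were distillable, one eigenvalue computation would answer the question. It was conjectured in 2000 that this is false \cite{DSSTT,DCLB}, and Faisal \cite{Faisal} proved the conjecture in November 2026. His theorem rules out one particular algorithm. To our knowledge, no hardness result for the distillability problem itself has been proved. The obstacle is the negative side of a reduction. It must produce states that resist every protocol on every number of copies, and they must do so for a reason that is computationally hard to detect. In this paper we construct such states.

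\subsection{Our Results}
We give a polynomial-time reduction from the NP-complete problem of splitting a family of triples. It outputs a rational density matrix $\rho$ on $\CC^d\otimes\CC^d$. If the triples can be split, then $\rho$ is distillable from one copy, and its distillable entanglement is at least $1/\poly(d)$. If they cannot, then $\rho$ yields neither Bell pairs nor secret key. Both conclusions hold throughout a ball of radius $1/\poly(d)$ around $\rho$ (Theorem \ref{thm:main}). It follows that distillability, $k$-copy distillability, key distillability, and positivity of the two-way capacities of a channel are all NP-hard. Moreover, unless NP $=$ coNP, no system of short certificates covers all undistillable states.

The proof rests on a new criterion for zero key (Theorem \ref{thm:criterion}). The criterion of \cite{Faisal} compares two Hermitian forms in the positive semidefinite order. That order survives tensor powers, but it can be checked efficiently. Our criterion uses a comparison on product vectors only. Such a comparison can express unsatisfiability, but in general it does not survive tensor powers. We show that it does survive, up to a factor of two, if it holds with a large margin and is backed by a very weak semidefinite comparison. The margin needs to be only logarithmic in the weakness, which leaves room for a reduction.

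\subsection{Related Work}
Deciding whether a state is separable is NP-hard \cite{Gurvits}, even at inverse polynomial accuracy \cite{Gharibian}. Huang \cite{Huang} deduced the NP-hardness of computing several entanglement measures, including entanglement cost and squashed entanglement. These measures vanish exactly on the separable states. Distillable entanglement and distillable key do not, so his argument does not reach them. The hardness of detecting ``secret correlations'' in \cite{LKK} is likewise a statement about separability. For channels, recent hardness and uncomputability results \cite{BMZ,Uncomputable} concern capacities without two-way classical assistance. Watrous \cite{Watrous} showed that the number of copies needed for distillation is unbounded, and Wolf, Cubitt and P\'erez-Garc\'{\i}a \cite{WCP} list distillability among the problems not known to be decidable.

The closest earlier work is the recent sequence of results on states with zero key. OpenAI \cite{OpenAI} constructed an entangled PPT state with zero key. Faisal \cite{Faisal} gave a semidefinite certificate of undistillability that applies to NPT states. Blakaj, Horodecki, Poszwa, Theurer and Winczewski \cite{Blakaj} showed that it implies zero key and that the certified family is closed under tensor products. Johnston and Lovitz \cite{JL} derived spectral conditions from these results.

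We take three ideas from \cite{OpenAI,Faisal,Blakaj}: writing a state as a local image of an auxiliary pure state, splitting that pure state according to Alice's two effects, and the resulting fourth-root bound. Lemmas \ref{lem:key} and \ref{lem:split} follow their arguments. We include the proofs because our hypotheses are different. The tensorization in Lemma \ref{lem:tensor} and the reduction are new. Comparing an eavesdropper with an auxiliary receiver is also familiar from classical key agreement \cite{GA}.

\section{Preliminaries}\label{sec:prelim}
All spaces are finite dimensional. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm, and $[\phi]=\phi\phi^*$ for a vector $\phi$. We let $\Omega=e_0\otimes e_0+e_1\otimes e_1\in\CC^2\otimes\CC^2$, so that $[\Omega]/2$ is a Bell state.

\subsection{Distillation Basics}
A positive semidefinite operator on $A\otimes B$ is \emph{separable} if it is a sum of products of positive semidefinite operators. A \emph{separable map} is a completely positive map whose Kraus operators are products $A_k\otimes B_k$. It need not preserve the trace. Every LOCC protocol is a separable map.

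{\bf Distillable Entanglement.} $E_D(\rho)$ is the best rate at which LOCC produces Bell pairs from copies of $\rho$ with vanishing error. The state is \emph{$k$-distillable} if local filters turn $\rho^{\otimes k}$ into an entangled two-qubit state. We have $E_D(\rho)>0$ if and only if $\rho$ is $k$-distillable for some $k$ \cite{HHH}.

{\bf Distillable Key.} $K_D(\rho)$ is the best rate of secret key against an eavesdropper who holds a purification and hears all communication. A \emph{private bit} is a state $\frac12\sum_{i,j\in\{0,1\}}|ii\rangle\langle jj|\otimes U_i\sigma U_j^*$, where each party holds one of the two qubits, $\sigma$ is a state of further systems shared by the parties, and $U_0,U_1$ are unitary. We use two published results.

\begin{theorem}[\cite{HHHO}]\label{thm:private}
$E_D(\rho)\le K_D(\rho)$. If $K_D(\rho)>0$, then LOCC protocols on tensor powers of $\rho$ produce states arbitrarily close, in trace norm, to private bits.
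\end{theorem}

\begin{theorem}[\cite{GB}]\label{thm:ball}
If $\Delta$ is a Hermitian operator on a bipartite space and $\|\Delta\|_2\le1$, then $I+\Delta$ is separable.
\end{theorem}

\subsection{The Fourth-Root Bound}
\begin{definition}
An operator $R\succeq0$ on $A\otimes B$ satisfies the \emph{fourth-root bound} if, for all $X_0,X_1\succeq0$ on $A$ and $Y_0,Y_1\succeq0$ on $B$,
\begin{equation}\label{eq:four}
\big\|D_{00}^{1/2}RD_{11}^{1/2}\big\|_1\le(p_{00}p_{01}p_{10}p_{11})^{1/4},\qquad\text{where } D_{ij}=X_i\otimes Y_j,\quad p_{ij}=\Tr(D_{ij}R).
\end{equation}
\end{definition}

\begin{lemma}[cf.\ \cite{Blakaj}]\label{lem:key}
Suppose that every tensor power of $R$ satisfies the fourth-root bound. Then no separable map takes a tensor power of $R$ to a state within trace norm $1/10$ of a private bit. In particular, if a state $\rho$ is the image of $R$ under a separable map, then $K_D(\rho)=E_D(\rho)=0$.
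\end{lemma}
\begin{proof}
Let $\tau=\sum_k(A_k\otimes B_k)R^{\otimes n}(A_k\otimes B_k)^*$ be the output state. Let $P_{ij}$ be the probability that its key qubits read $ij$. Put $A_{ki}=(\langle i|\otimes I)A_k$ and $B_{kj}=(\langle j|\otimes I)B_k$. The block of $\tau$ between $|00\rangle$ and $|11\rangle$ is
\[
\tau_{00,11}=\sum_k(A_{k0}\otimes B_{k0})R^{\otimes n}(A_{k1}\otimes B_{k1})^*.
\]
By polar decomposition, the trace norm of the $k$th term is the left side of \eqref{eq:four} for $R^{\otimes n}$, with $X_i=A_{ki}^*A_{ki}$ and $Y_j=B_{kj}^*B_{kj}$. Summing over $k$ and using H\"older's inequality gives $\|\tau_{00,11}\|_1\le(P_{00}P_{01}P_{10}P_{11})^{1/4}$. If $\tau$ is within $1/10$ of a private bit, the left side is at least $0.4$, while $P_{01},P_{10}\le0.1$ makes the right side at most $\sqrt{0.1}<0.4$. This proves the first claim. The second follows from Theorem \ref{thm:private}, since compositions and tensor products of separable maps are separable.
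\end{proof}

\subsection{Forms and Factorizations}
For an operator $R$ on a space $Y$ and a linear functional $y\in Y^*$, viewed as a row vector, write $R[y]=yRy^*$. Given a second space $H$, a \emph{form} is a Hermitian form on $H\otimes Y^*$. A form $F$ is determined by its values $F(z,y)$ on the product vectors $z\otimes y$. Two different orders will be important:
\begin{itemize}
\item $F\succeq G$ means that $F-G$ is positive semidefinite;
\item $F\ge G$ means only that $F(z,y)\ge G(z,y)$ for all $z\in H$ and $y\in Y^*$.
\end{itemize}
A form is \emph{entanglement breaking} (EB) if it is a finite sum $\sum_\omega|f_\omega(z)|^2\sigma_\omega[y]$, with linear functionals $f_\omega$ and operators $\sigma_\omega\succeq0$. Equivalently, its matrix is separable across $H:Y^*$. Sums and tensor products of EB forms are EB. The tensor power $F^{\otimes n}$ is a form on $H^{\otimes n}\otimes(Y^{\otimes n})^*$. Its arguments $z$ and $y$ may each be entangled across the $n$ copies.

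\begin{fact}\label{fact:orders}
(i) If $F\succeq G\succeq0$, then $F^{\otimes n}\succeq G^{\otimes n}$. (ii) If $F\ge0$ and $S$ is EB, then $F\otimes S\ge0$.
\end{fact}
Part (i) is standard. For (ii), it suffices to consider $S(z,y)=|f(z)|^2|y(\phi)|^2$. Contracting the second factor of $z$ with $f$, and that of $y$ with $\phi$, turns each value of $F\otimes S$ into a value of $F$ on a product vector.

A \emph{factorization} of an operator $R$ on $Y=A\otimes B$ is an identity $R=(\cL\otimes\cM)([\chi])$. Here $\chi\in H=H_A\otimes H_B$, and $\cL$ and $\cM$ are completely positive maps from the operators on $H_A$ and $H_B$ to those on $A$ and $B$. The \emph{form of the factorization} is
\[
J(z,y)=\big((\cL\otimes\cM)([z])\big)[y].
\]
It satisfies $J\succeq0$ and $J(\chi,y)=R[y]$.

\section{A Family of Hard States}\label{sec:model}
\subsection{Set Splitting}
We reduce from the following NP-complete problem \cite{Lovasz}.

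\begin{problem}[Set Splitting]
Given a nonempty family of distinct three-element subsets of $\{1,\dots,m\}$, decide whether some $\sigma\in\{0,1\}^m$ is nonconstant on every one of them. Such a $\sigma$ is called a \emph{splitting}.
\end{problem}

Let $p_1,\dots,p_M$ be the following affine polynomials: each variable $x_1,\dots,x_m$, and $x_a+x_b+x_c-1$ for each triple $\{a,b,c\}$. Put $q_j=1-p_j$ and $\cU=\{1,p_1,q_1,\dots,p_M,q_M\}$. A splitting is exactly a point at which every $p_j$ takes a value in $\{0,1\}$.

\begin{fact}\label{fact:round}
If there is no splitting, then for every $\xi\in\CC^m$ some $j$ has $|p_j(\xi)|\ge1/5$ and $|q_j(\xi)|\ge1/5$.
\end{fact}
Otherwise, round each coordinate of $\xi$ to the nearer of $0$ and $1$. At the rounded point, each $p_j$ is an integer at distance less than $4/5$ from $\{0,1\}$, so the point is a splitting.

\subsection{A Network of Product Operators}
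Let $A=B$ be the space of polynomials of degree at most two in $x_1,\dots,x_m$ with coefficients in $\CC^2$. The products of monomials with $e_0,e_1$ form its orthonormal basis, and its dimension is $d=(m+1)(m+2)$. We identify $\CC^2$ with the constant polynomials. For operators $\alpha,\beta\succeq0$, write $\alpha\boxtimes\beta=\alpha\otimes\overline\beta$, where the bar is entrywise conjugation. Let
\[
\Sigma=\{e_0,\ e_1,\ e_0+e_1,\ e_0+ie_1\},\qquad\pi=\sum_{s\in\Sigma}[s].
\]
The four vectors $s\otimes\overline s$ with $s\in\Sigma$ form a basis of $\CC^2\otimes\CC^2$.

Fix a sufficiently large absolute constant $K_0\in\mathbb N$, and set
\[
K=K_0M^4,\qquad W=K^{17},\qquad t=K^{-18}.
\]
All constants hidden in $O(\cdot)$ are absolute and do not depend on $K_0$. Let $\Lambda$ be the set of arrays $\lambda=(\lambda_{s,u})_{s\in\Sigma,u\in\cU}$ with entries in the grid $\{(a+bi)/K^9:a,b\in\{1,\dots,K^9\}\}$. Put $\mu=1/|\Lambda|$, and let $\Ex$ and $\Pr$ refer to a uniformly random $\lambda\in\Lambda$. For $\lambda\in\Lambda$, and for any $\ell\in A$ of degree at most one, define
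\[
\ell_\lambda=\sum_{s\in\Sigma}\sum_{u\in\cU}\lambda_{s,u}\,us,\qquad
\alpha(\ell)=\sum_{u\in\cU}[u\ell]+\sum_{j=1}^M\sum_{s\in\Sigma}[p_jq_js].
\]
A \emph{type} is a quadruple $(f_1,f_2,f_3,f_4)$ that equals
\[
(p_j,p_j,q_j,q_j),\qquad(p_j,q_j,p_j,q_j)\qquad\text{or}\qquad(q_j,p_j,q_j,p_j)
\]
for some $j$. We now define a graph in which each vertex $v$ carries a product operator $R_v$.

{\bf Terminals.} Each $s\in\Sigma$ is a vertex, with $R_s=2W\,\alpha(s)\boxtimes\alpha(s)$.

{\bf Samples.} Each $\lambda\in\Lambda$ is a vertex, with $R_\lambda=4\mu W\,(\alpha(\ell_\lambda)+t\pi)\boxtimes(\alpha(\ell_\lambda)+t\pi)$.

{\bf Bridges.} For each terminal $s$, sample $\lambda$ and type $(f_1,f_2,f_3,f_4)$ there is a vertex $b$, with
\[
R_b=\mu W\,([f_1s]+[f_3\ell_\lambda])\boxtimes([f_2s]+[f_4\ell_\lambda]).
\]
It is adjacent to $s$ and to $\lambda$. These two edges carry the operators
\[
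G_{sb}=\mu W\,[f_1s]\boxtimes[f_2s],\qquad G_{b\lambda}=\mu W\,[f_3\ell_\lambda]\boxtimes[f_4\ell_\lambda].
\]

{\bf The Hub.} There is one more vertex $\star$, with $R_\star=K^{-1}(\Ex\,\alpha(\ell_\lambda)+2\pi)\boxtimes\pi$. It is adjacent to all terminals and samples, by edges that carry
\[
G_{\star s}=K^{-1}[s]\boxtimes[s],\qquad G_{\star\lambda}=\mu K^{-1}(\alpha(\ell_\lambda)+t\pi)\boxtimes\pi.
\]

The edges are used only in the analysis. For a fixed functional $y$, the numbers $G_{vv'}[y]$ turn the graph into an electrical network. A splitting gives a functional for which every bridge has an edge of conductance zero. We will show that, without a splitting, a terminal seen by $y$ stays strongly connected to almost all samples. Each vertex operator is large enough to pay for its edges.

\begin{lemma}\label{lem:capacity}
For every vertex $v$ we have $R_v-\sum_{v'\sim v}G_{vv'}\succeq0$. For a terminal $s$, this difference is at least $W[s]\boxtimes[s]$.
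\end{lemma}
\begin{proof}
At a bridge, the two edge operators are two of the four terms in the expansion of $R_b$. Different types have different pairs $(f_1,f_2)$, and different pairs $(f_3,f_4)$.

At a terminal, the bridge edges therefore sum to $W$ times a sum of distinct terms $[us]\boxtimes[u's]$ of $\alpha(s)\boxtimes\alpha(s)$, and the term $u=u'=1$ is not among them. After we also subtract the hub edge, at least $(2W-K^{-1})[s]\boxtimes[s]$ remains.

At a sample, the bridge edges from the four terminals sum to at most $4\mu W\alpha(\ell_\lambda)\boxtimes\alpha(\ell_\lambda)$. Since $Wt=K^{-1}$, the hub edge is $\mu W(\alpha(\ell_\lambda)+t\pi)\boxtimes t\pi$. The sum of these is at most $R_\lambda$.

At the hub, use $t\le1$ and $\sum_s[s]\boxtimes[s]\preceq\pi\boxtimes\pi$.
\end{proof}

\subsection{The State}
We add one entangled operator, supported on the constants $\CC^2\otimes\CC^2$. Let $\cD(X)=X+\frac15\Tr(X)I$ on $\CC^2$, and put
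\begin{equation}\label{eq:state}
R_0=(\cD\otimes\cD)([\Omega])=[\Omega]+\tfrac{12}{25}I_4,\qquad R=R_0+\sum_vR_v,\qquad\rho=\frac{R+I/K}{Z},
\end{equation}
where $Z=\Tr(R+I/K)$.

The graph has exponentially many vertices, but $\rho$ is computable in polynomial time. Indeed, each entry of $R$ is a sum of polynomially many averages of monomials of degree at most four in the independent variables $\lambda_{s,u}$ and their conjugates. Each average is a product of at most four moments of the grid. This also shows that $Z\le K^{O(1)}$, and that the entries of $\rho$ are Gaussian integers of size $K^{O(1)}$ divided by a common denominator of size $K^{O(1)}$. Since $m\le M\le m+m^3$, these quantities are polynomial in $d$.

\section{Domination on Product Vectors Rules Out Secret Key}\label{sec:criterion}
This section does not depend on the construction above. We prove the following criterion.

\begin{theorem}\label{thm:criterion}
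Let $R=(\cL\otimes\cM)([\chi])$ be a factorization with form $J$. Let $0<\theta\le1$ and $\beta\ge4\log_2(2/\theta)$. Suppose that there are forms $C,N\succeq0$ and an EB form $P$ such that
\begin{itemize}
\item[(a)] $C+P\preceq J$;
\item[(b)] the form $S=C+N$ is EB, and $S(\chi,y)=R[y]$ for all $y$;
\item[(c)] $P\succeq\theta N$ and $P\ge\beta N$.
\end{itemize}
Then every tensor power of $R$ satisfies the fourth-root bound.
\end{theorem}

The EB form $S$ describes a measurement by the eavesdropper, from whose outcome she can estimate any vector $z$. The form $N$ is the extra error that this costs her, and $P$ is the slack in $J$ that pays for it. If $P\succeq N$, then $J\succeq S$, and Fact \ref{fact:orders}(i) handles all tensor powers. In our application, however, $\theta$ is tiny. The inequality $P\ge\beta N$ cannot simply be applied one copy at a time, because the forms $C$ on the other copies may create entanglement between $z$ and $y$. We get around this by applying it only after $N$ has been added on all the other copies, and then removing $N$ by convexity.

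\subsection*{From One Copy to All Copies}
\begin{lemma}\label{lem:tensor}
Under the hypotheses of Theorem \ref{thm:criterion}, $2J^{\otimes n}\ge S^{\otimes n}$ for every $n$.
\end{lemma}
\begin{proof}
Fix $z\in H^{\otimes n}$ and $y\in(Y^{\otimes n})^*$. For $0\le k\le n$ define
\[
F_k(r)=\sum_{U\subseteq\{1,\dots,n\},\ |U|=k}\Big((P/2)^{\otimes U}\otimes(C+rN)^{\otimes U^c}\Big)(z,y),
\]
where the exponents indicate the copies on which each form acts. Put $F_{n+1}=0$. Since $P,C,N\succeq0$, each $F_k$ is a polynomial in $r$ with nonnegative coefficients. We have $F_0(1)=S^{\otimes n}(z,y)$, and we may assume that this is positive. By (a) and (c), $J\succeq C+(\theta/2)N+P/2$. Fact \ref{fact:orders}(i) then gives
\begin{equation}\label{eq:lower}
J^{\otimes n}(z,y)\ge\sum_kF_k(\theta/2).
\end{equation}

The derivative $F_k'(1)$ is a sum over pairs $(U,i)$ with $i\notin U$. The corresponding term has $P/2$ on $U$, $N$ on copy $i$, and $S$ on the remaining copies. All factors other than $N$ are EB. By Fact \ref{fact:orders}(ii), replacing $N$ with $P/\beta$ cannot decrease the term. Each set $U\cup\{i\}$ arises $k+1$ times, so
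\begin{equation}\label{eq:derivative}
F_k'(1)\le\frac{2(k+1)}{\beta}F_{k+1}(1).
\end{equation}

Choose $k$ to maximize $2^{-k}F_k(1)$. Then $F_k(1)\ge2^kF_0(1)>0$ and $F_{k+1}(1)\le2F_k(1)$. The coefficients of $F_k(r)/F_k(1)$ form a probability distribution on the exponents of $r$. Its mean is $F_k'(1)/F_k(1)$, which is at most $4(k+1)/\beta$ by \eqref{eq:derivative}. Jensen's inequality and the hypothesis on $\beta$ give
\[
F_k(\theta/2)\ge(\theta/2)^{4(k+1)/\beta}F_k(1)\ge2^{-(k+1)}F_k(1)\ge\tfrac12F_0(1).
\]
Together with \eqref{eq:lower}, this proves the lemma.
\end{proof}

\subsection*{From Domination to the Fourth-Root Bound}
The next lemma adapts the splitting argument of \cite{OpenAI,Faisal}, as presented in \cite{Blakaj}.

\begin{lemma}\label{lem:split}
Let $R=(\cL\otimes\cM)([\chi])$ have form $J$. Let $S$ be an EB form with $S(\chi,y)=R[y]$ for all $y$, and with $2J^{\otimes n}\ge S^{\otimes n}$ for all $n$. Then every tensor power of $R$ satisfies the fourth-root bound.
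\end{lemma}
\begin{proof}
The hypotheses pass to $R^{\otimes n}$, so it suffices to prove \eqref{eq:four} for $R$. Fix $X_i,Y_j$, and let $\nu$ be the left side of \eqref{eq:four}. Put $E_i=\cL^*(X_i)$ and $F_j=\cM^*(Y_j)$.

Two positive semidefinite forms can be diagonalized simultaneously. So $H_A$ has a basis $(\phi_k)$, not necessarily orthonormal, with $\phi_k^*E_i\phi_l=0$ for $k\ne l$ and $i=0,1$. Write $\chi=\sum_k\phi_k\otimes\psi_k$. Let $v$ be the sum of the terms with $\phi_k^*E_0\phi_k\ge\phi_k^*E_1\phi_k$, and let $w=\chi-v$. Set $a_{ij}=v^*(E_i\otimes F_j)v$ and $b_{ij}=w^*(E_i\otimes F_j)w$. All cross terms vanish, and hence
\begin{equation}\label{eq:ab}
p_{ij}=a_{ij}+b_{ij},\qquad a_{11}\le a_{01},\qquad b_{00}\le b_{10}.
\end{equation}

Write $S(z,y)=\sum_\omega|f_\omega(z)|^2\sigma_\omega[y]$, so that $R=\sum_\omega|f_\omega(\chi)|^2\sigma_\omega$. Put $c_{ij}(\omega)=\Tr(D_{ij}\sigma_\omega)$. Summing the inequality $S\le2J$ over a rank-one decomposition of $D_{ij}$ gives
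\[
\sum_\omega|f_\omega(v)|^2c_{ij}(\omega)\le2a_{ij},\qquad\sum_\omega|f_\omega(w)|^2c_{ij}(\omega)\le2b_{ij}.
\]
H\"older's inequality gives $\|D_{00}^{1/2}\sigma_\omega D_{11}^{1/2}\|_1\le\sqrt{c_{00}(\omega)c_{11}(\omega)}$. By Cauchy--Schwarz and \eqref{eq:ab},
\begin{align*}
\nu&\le2\sum_\omega\big(|f_\omega(v)|^2+|f_\omega(w)|^2\big)\sqrt{c_{00}(\omega)c_{11}(\omega)}\\
&\le4\sqrt{a_{00}a_{11}}+4\sqrt{b_{00}b_{11}}\ \le\ 4\sqrt{p_{00}p_{01}}+4\sqrt{p_{10}p_{11}}.
\end{align*}
Replacing $(X_0,X_1)$ with $(rX_0,X_1/r)$ leaves $\nu$ unchanged. Taking the infimum over $r>0$ yields $\nu\le8(p_{00}p_{01}p_{10}p_{11})^{1/4}$. Finally, apply this bound to $R^{\otimes k}$ with the operators $X_i^{\otimes k}$ and $Y_j^{\otimes k}$. It gives $\nu^k\le8(p_{00}p_{01}p_{10}p_{11})^{k/4}$. Take $k$th roots and let $k\to\infty$.
\end{proof}

Lemmas \ref{lem:tensor} and \ref{lem:split} together prove Theorem \ref{thm:criterion}.

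\section{Deciding Distillability is NP-Hard}\label{sec:main}
We now return to the state $\rho$ of Equation \eqref{eq:state}.

\begin{theorem}\label{thm:main}
There are a constant $c_0$ and a polynomial-time algorithm that maps each instance of Set Splitting to a density matrix $\rho$ on $\CC^d\otimes\CC^d$, with Gaussian rational entries, with the following property. For every state $\rho'$ with $\|\rho'-\rho\|_2\le d^{-c_0}$:
\begin{itemize}
\item[(1)] if the instance has a splitting, then $\rho'$ is $1$-distillable and $E_D(\rho')\ge d^{-c_0}$;
\item[(2)] if the instance has no splitting, then $K_D(\rho')=E_D(\rho')=0$.
\end{itemize}
\end{theorem}

Take $c_0$ large enough that $d^{-c_0}\le1/(KZ)$. By Theorem \ref{thm:ball}, every state $\rho'$ in the ball then satisfies
\begin{equation}\label{eq:noise}
Z\rho'=R+R',\qquad\text{where $R'$ is separable and }R'\preceq(2/K)I.
\end{equation}
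Part (1) is a direct computation, and most of the work goes into part (2).

\subsection*{A Splitting Gives a Distillation Protocol}
Let $\sigma$ be a splitting, and let $V:A\to\CC^2$ evaluate a polynomial at $\sigma$. The matrix $V$ is real, and $VV^*=\nu I$ with $1\le\nu\le d$. For an operator $X$ on $A\otimes B$, put
\[
\Phi(X)=\Tr\big[(I-[\Omega])(V\otimes V)X(V\otimes V)^*\big].
\]
If $X=\alpha\boxtimes\beta$, and $\alpha'=V\alpha V^*$ and $\beta'=V\beta V^*$, then
\[
\Phi(X)=\Tr\alpha'\Tr\beta'-\Tr(\alpha'\beta')\le\Tr\alpha'\Tr\beta'.
\]
In particular, $\Phi(X)=0$ if $\alpha'$ and $\beta'$ are multiples, possibly zero, of the same rank-one operator.

At $\sigma$, one of $p_j,q_j$ equals $1$ and the other equals $0$. Hence $V\alpha(\ell)V^*=(M+1)[\ell(\sigma)]$, and $\Phi(\alpha(\ell)\boxtimes\alpha(\ell))=0$ for every $\ell$. So the terminals contribute nothing. The bridges contribute nothing either. For the type $(p_j,p_j,q_j,q_j)$, the two factors of $R_b$ are mapped to multiples of the same rank-one operator. For the other two types, one factor is mapped to zero.

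We have $\Tr(V\alpha(\ell_\lambda)V^*)=O(M^3)$ and $Wt=1/K$, so the samples and the hub together contribute $O(M^3/K)$. By \eqref{eq:noise}, $\Phi(R')=O(d^2/K)=O(M^4/K)$. Finally, $\Phi(R_0)=-2+2\cdot\frac{12}{25}=-\frac{26}{25}$. For large $K_0$, we conclude that $\Phi(\rho')\le-1/Z$.

Let both parties apply the filter $V/\sqrt\nu$. The unnormalized two-qubit output $\tau$ satisfies $\Tr\tau\le1$ and $\Tr([\Omega]\tau)\ge\Tr\tau+\gamma$, where $\gamma=1/(Zd^2)$. Since $[\Omega]\preceq2I$, the filters succeed with probability at least $\gamma$. On success, the output has Bell fidelity at least $(1+\gamma)/2$, so it is entangled. Thus $\rho'$ is $1$-distillable.

For the rate, we use the recurrence protocol of \cite{BBPSSW}. Twirl the output to $r[\Omega]/2+(1-r)I/4$, where $r\ge1/3+2\gamma/3$. One round consumes two pairs, succeeds with probability at least $1/2$, and replaces $r$ with $r'=(2r+4r^2)/(3+3r^2)$. Therefore,
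\[
r'-\tfrac13=\frac{1+r}{1+r^2}\big(r-\tfrac13\big)\ge1.09\big(r-\tfrac13\big)\qquad\text{for }\tfrac13\le r\le\tfrac45.
\]
After $O(\log(1/\gamma))$ rounds we have $r\ge4/5$, where hashing has rate at least $0.15$ \cite{BDSW}. Each round keeps at least a quarter of the pairs on average. Hence $E_D(\rho')\ge\gamma^{O(1)}$. After increasing $c_0$ if necessary, this proves part (1).

\subsection*{Without a Splitting, the Network is Well Connected}
Let $z$ assign a complex number $z_v$ to each vertex, and let $y\in(A\otimes B)^*$. Write $y(\phi,\phi')=y(\phi\otimes\overline{\phi'})$, so that $([\phi]\boxtimes[\phi'])[y]=|y(\phi,\phi')|^2$. Define
\[
y_s=y(s,s),\qquad\hat z=\Ex\,z_\lambda,\qquad\cE(z,y)=\sum_{\text{edges }vv'}|z_v-z_{v'}|^2\,G_{vv'}[y].
\]
The form $\cE$ is the energy of the potential $z$ in the network, and it is EB. The next lemma supplies the two inequalities in condition (c). It is the only place where we use the absence of a splitting.

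\begin{lemma}\label{lem:connect}
Let $N_0(z,y)=\sum_{s\in\Sigma}|z_s-\hat z|^2|y_s|^2$. Then $N_0\preceq2K^{19}\cE$. If there is no splitting, then also $N_0\le O(1/K)\,\cE$.
\end{lemma}
\begin{proof}
The inequality $|z_s-\hat z|^2\le2|z_s-z_\star|^2+2\,\Ex|z_\star-z_\lambda|^2$ compares Hermitian forms in $z$. It therefore holds in the order $\preceq$ after we multiply by $|y_s|^2$ and sum over $s$. Since $G_{\star s}=K^{-1}[s]\boxtimes[s]$ and $G_{\star\lambda}\succeq\mu K^{-19}\sum_s[s]\boxtimes[s]$, the first claim follows.

For the second claim, fix $z$, $y$ and $s$, and write $\cE=\cE(z,y)$. We may assume that $y_s\ne0$, and by scaling that $y_s=1$. We must show that $|z_s-\hat z|^2=O(\cE/K)$. Put $\epsilon=K^{-4}$.

\emph{Step 1: choosing a type.} Let $\xi_k=y(x_ks,s)$ for $1\le k\le m$. Then $y(us,s)=u(\xi)$ for every affine $u$. By Fact \ref{fact:round}, there are $p=p_j$ and $q=q_j$ with $|p(\xi)|,|q(\xi)|\ge1/5$. Since $p+q=1$,
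\[
p(\xi)=y(ps,ps)+y(ps,qs),\qquad q(\xi)=y(qs,ps)+y(qs,qs).
\]
Either one of $y(ps,qs)$ and $y(qs,ps)$ has modulus at least $1/10$, or both $y(ps,ps)$ and $y(qs,qs)$ do. In each case, some type $(f_1,f_2,f_3,f_4)$ satisfies
\begin{equation}\label{eq:type}
|y(f_1s,f_2s)|\ge\tfrac1{10},\qquad|y(f_3s,f_4s)|\ge\tfrac1{10}.
\end{equation}

\emph{Step 2: almost all bridges of this type conduct.} Call $\lambda$ \emph{bad} if $|y(f_3\ell_\lambda,f_4\ell_\lambda)|<\epsilon^2/10$, and \emph{good} otherwise. Fix all real and imaginary parts of the entries of $\lambda$ except $r=\Re\lambda_{s,1}$. Then $y(f_3\ell_\lambda,f_4\ell_\lambda)$ is a quadratic polynomial in $r$ with leading coefficient $y(f_3s,f_4s)$. By \eqref{eq:type}, $\lambda$ is bad only if $r$ is within $\epsilon$ of one of the two complex roots. The grid spacing is less than $\epsilon$, so $\Pr[\text{bad}]\le6\epsilon$.

For a good $\lambda$, let $b$ be the bridge of our type between $s$ and $\lambda$. Both of its edges have conductance at least $\mu W\epsilon^4/100=\mu K/100$. Moreover, $|z_s-z_\lambda|^2\le2|z_s-z_b|^2+2|z_b-z_\lambda|^2$, and different samples use different edges. Therefore,
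\begin{equation}\label{eq:good}
\Ex\big[\one_{\rm good}|z_s-z_\lambda|^2\big]\le200\,\cE/K.
\end{equation}

\emph{Step 3: hub edges are rarely weak.} Write $G_{\star\lambda}[y]=\mu h(\lambda)/K$. By the definition of $G_{\star\lambda}$,
\[
h(\lambda)\ge t+|y(pqs,s)|^2+|y(p\ell_\lambda,s)|^2+|y(q\ell_\lambda,s)|^2.
\]
We claim that $\Pr[h\le\tau]=O(\tau^2)$ for all $\tau>0$. The probability is zero unless $\tau\ge t$ and $|y(pqs,s)|\le\sqrt\tau$, so assume both. Fix all entries of $\lambda$ except $\zeta=\lambda_{s,p}$ and $\zeta'=\lambda_{s,q}$, and write $\ell_\lambda=\zeta ps+\zeta'qs+\ell'$. From $p^2=p-pq$ we get
\[
y(p\ell_\lambda,s)=\zeta\,p(\xi)+(\zeta'-\zeta)\,y(pqs,s)+y(p\ell',s).
\]
Since $|\zeta'-\zeta|\le2$, the event $h\le\tau$ forces $|\zeta\,p(\xi)+y(p\ell',s)|\le3\sqrt\tau$. So $\zeta$ lies in a fixed disc of radius $15\sqrt\tau$. The same argument with $q$ puts $\zeta'$ in a fixed disc of the same radius. The grid spacing is $\sqrt t\le\sqrt\tau$, so each of these two independent events has probability $O(\tau)$. This proves the claim.

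Summing over the ranges $2^{-k-1}\tau<h\le2^{-k}\tau$ gives $\Ex[\one_{h\le\tau}/h]=O(\tau)$. With $\tau=\sqrt\epsilon$, we obtain
\begin{equation}\label{eq:bad}
\Ex[\one_{\rm bad}/h]\le\Pr[\text{bad}]/\sqrt\epsilon+O(\sqrt\epsilon)=O(K^{-2}).
\end{equation}

\emph{Step 4: routing the bad samples through the hub.} We have
\[
z_s-\hat z=\Ex\big[\one_{\rm good}(z_s-z_\lambda)\big]+\Pr[\text{bad}]\,(z_s-z_\star)+\Ex\big[\one_{\rm bad}(z_\star-z_\lambda)\big].
\]
The squared modulus of the first term is $O(\cE/K)$ by \eqref{eq:good}. That of the second is at most $36\epsilon^2K\cE$, because $G_{\star s}[y]=1/K$. By Cauchy--Schwarz and \eqref{eq:bad}, that of the third is at most
\[
\Ex[\one_{\rm bad}/h]\cdot\Ex\big[h\,|z_\star-z_\lambda|^2\big]\le O(K^{-2})\cdot K\cE.
\]
Hence $|z_s-\hat z|^2=O(\cE/K)$, as required.
\end{proof}

\subsection*{A Well-Connected Network Absorbs the Entanglement}
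\begin{lemma}\label{lem:absorb}
If there is no splitting, then $R$ satisfies the hypotheses of Theorem \ref{thm:criterion}.
\end{lemma}
\begin{proof}
\emph{The factorization.} Write $R_v=\alpha_v\otimes\beta_v$ with $\alpha_v,\beta_v\succeq0$. Let $H_A=H_B$ be the direct sum of $\CC^2$ and a space with one orthonormal basis vector $e_v$ for each vertex. For an operator $X$ on this space, let $X_0$ be its block on $\CC^2$. Put
\[
\cL(X)=\cD(X_0)+\sum_vX_{vv}\alpha_v,\qquad\cM(X)=\cD(X_0)+\sum_vX_{vv}\beta_v,\qquad\chi=\Omega+\sum_ve_v\otimes e_v.
\]
Then $R=(\cL\otimes\cM)([\chi])$. For $z\in H_A\otimes H_B$, let $z_v$ be the coefficient of $e_v\otimes e_v$, and let $z_0$ be the component in $\CC^2\otimes\CC^2$.

Let $\by=(y_s)_{s\in\Sigma}\in\CC^4$. These are coordinates for the restriction of $y$ to $\CC^2\otimes\CC^2$. Hence $((\cD\otimes\cD)([z_0]))[y]=Q(z_0\otimes\by)$ for a fixed Hermitian form $Q$ on $\CC^4\otimes\CC^4$. The map $X\mapsto(\cD\otimes\cD)(X)-\frac1{25}\Tr(X)I$ is completely positive, so $Q$ is positive definite. Fix an absolute constant $c>0$ with $Q\succeq2c\|\cdot\|^2$. We write $Q(\cdot,\cdot)$ for the associated sesquilinear form.

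The following vectors depend linearly on $z\otimes y$:
\[
w=z_0\otimes\by,\qquad g=(z_sy_s)_{s\in\Sigma},\qquad\hat g=\hat z\,\by,\qquad e=g-\hat g,
\]
\[
\psi=w-\Omega\otimes g,\qquad\hat\psi=w-\Omega\otimes\hat g=\psi+\Omega\otimes e.
\]
We extend them linearly to all of $H\otimes(A\otimes B)^*$, so that Hermitian expressions in them are forms. Note that $\|e\|^2=N_0$. Note also that $\|\psi\|^2=\sum_s\|z_0-z_s\Omega\|^2|y_s|^2$ is EB.

Put $\kappa=K^{1/2}$ and $\eta=K^{-1/4}$. For large $K_0$, the number $\eta$ is small and the product $\kappa\eta$ is large. On each edge, use the identity $|z_v|^2+|z_{v'}|^2=\frac12|z_v-z_{v'}|^2+\frac12|z_v+z_{v'}|^2$. By Lemma \ref{lem:capacity} and $\kappa\le W$, this gives
\begin{equation}\label{eq:T}
\sum_v|z_v|^2R_v[y]=\tfrac12\cE+\kappa\|g\|^2+T
\end{equation}
for an EB form $T$. The form $J$ is the sum of \eqref{eq:T}, $Q(w)$, and positive semidefinite terms from pairs of different summands of $H_A$ and $H_B$. Hence
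\begin{equation}\label{eq:J}
J\succeq\tfrac12\cE+\kappa\|g\|^2+T+Q(w).
\end{equation}

\emph{The forms.} Define
\begin{align*}
P&=\tfrac12\cE+c\|\psi\|^2,\\
C&=T+\kappa\|g\|^2+Q(w)-Q(\psi)+\eta\|\psi\|^2,\\
S&=T+\kappa\|g\|^2+\kappa\|e\|^2+Q(w)-Q(\hat\psi)+2\eta\|\hat\psi\|^2,
\end{align*}
and $N=S-C$. The form $P$ is EB. The next two estimates hold on all vectors, product or not. First,
\[
Q(w)-Q(\psi)=Q(\Omega\otimes g)+2\Re Q(\Omega\otimes g,\psi)\ge-O(\|g\|\,\|\psi\|).
\]
Since $\kappa\eta$ is large, this gives $C\succeq0$. Second, substituting $\hat\psi=\psi+\Omega\otimes e$ shows that
\[
\Big|N-\kappa\|e\|^2-\eta\|\psi\|^2\Big|=O\big(\|e\|\,\|\psi\|+\|e\|^2\big).
\]
Again since $\kappa\eta$ is large,
\begin{equation}\label{eq:N}
0\preceq N\preceq2\kappa N_0+2\eta\|\psi\|^2.
\end{equation}

\emph{Condition (a).} By \eqref{eq:J} and $\eta\le c$, we have $J-C-P\succeq Q(\psi)-(\eta+c)\|\psi\|^2\succeq0$.

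\emph{Condition (b).} The parallelogram law gives $\|g\|^2+\|e\|^2=\frac12\|g+e\|^2+\frac12\|\hat g\|^2$. Therefore,
\[
S=T+\tfrac\kappa2\|g+e\|^2+Q(\Omega\otimes\hat g)+\Big(\tfrac\kappa2\|\hat g\|^2+2\Re Q(\Omega\otimes\hat g,\hat\psi)+2\eta\|\hat\psi\|^2\Big).
\]
The first three terms are EB, because $\|g+e\|^2=\sum_s|2z_s-\hat z|^2|y_s|^2$ and $Q(\Omega\otimes\hat g)=|\hat z|^2R_0[y]$. For the last term, note that $\hat\psi=(z_0-\hat z\Omega)\otimes\by$. So that term is a form in $z'\otimes\by$, where
\[
z'=\big(\sqrt{\kappa/2}\,\hat z,\ \sqrt{2\eta}\,(z_0-\hat z\Omega)\big)\in\CC^5
\]
is linear in $z$. Its matrix on $\CC^5\otimes\CC^4$ is $I+\Delta$ with $\|\Delta\|_2=O((\kappa\eta)^{-1/2})\le1$. By Theorem \ref{thm:ball}, it is EB too. Thus $S$ is EB.

At $z=\chi$, every $z_v$ equals $1$ and $z_0=\Omega$, so $e$, $\hat\psi$ and $\cE$ vanish. By \eqref{eq:T}, $S(\chi,y)=\sum_vR_v[y]+R_0[y]=R[y]$.

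\emph{Condition (c).} Combine \eqref{eq:N} with the two parts of Lemma \ref{lem:connect}. For large $K_0$,
\[
N\preceq4\kappa K^{19}\cE+2\eta\|\psi\|^2\preceq K^{20}P,\qquad N\le O(\kappa/K)\,\cE+2\eta\|\psi\|^2\le O(K^{-1/4})\,P.
\]
So (c) holds with $\theta=K^{-20}$ and with $\beta$ a positive constant multiple of $K^{1/4}$. For large $K_0$, we have $\beta\ge4\log_2(2K^{20})$, as required.
\end{proof}

By Lemma \ref{lem:absorb} and Theorem \ref{thm:criterion}, every tensor power of $R$ satisfies the fourth-root bound. By \eqref{eq:noise}, $\rho'$ is the image of $R$ under the separable map $X\mapsto(X+\Tr(X)R'/\Tr R)/Z$. Lemma \ref{lem:key} now gives part (2), and the proof of Theorem \ref{thm:main} is complete.

\section{Consequences of the Hardness Theorem}\label{sec:cons}
The two cases of Theorem \ref{thm:main} lie on opposite sides of all the usual notions of distillability. The following corollary is therefore immediate.

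\begin{corollary}\label{cor:states}
Given the density matrix of a state $\rho$ on $\CC^d\otimes\CC^d$, each of the following problems is NP-hard:

(1) deciding whether $\rho$ is distillable;

(2) deciding whether $\rho$ is $k$-distillable, for any given $k\ge1$;

(3) deciding whether $K_D(\rho)>0$;

(4) approximating $E_D(\rho)$ or $K_D(\rho)$ within any multiplicative factor, or within additive error $d^{-c_0}/3$.
\end{corollary}

These problems stay hard when $\rho$ is known only to inverse polynomial accuracy, as it would be after tomography. They also stay hard when $\rho$ is promised to be NPT. Indeed, if the reduction outputs a PPT state, then the instance has no splitting, and we can output instead the NPT state $(23I-3\,\mathrm{SWAP})/1448$ on $\CC^8\otimes\CC^8$, which has zero key \cite{Faisal,Blakaj}. So recognizing NPT bound entanglement is coNP-hard. In particular, unless NP $=$ coNP, semidefinite certificates of polynomial size cannot account for all undistillable states, and neither can any other polynomial-size certificates that are checkable in polynomial time.

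The theorem also applies to channels. Let $Q_2$ and $P_2$ denote the quantum capacity and the secret-key capacity assisted by unlimited two-way classical communication. They satisfy $Q_2\le P_2$. If $P_2>0$, then adaptive LOCC-assisted protocols produce states arbitrarily close to private bits \cite{WTB}.

\begin{corollary}
Given the Choi matrix of a channel with input dimension $d$, it is NP-hard to distinguish $Q_2\ge d^{-c_0-1}$ from $P_2=Q_2=0$.
\end{corollary}
\begin{proof}
Let $\rho$ be the state of Theorem \ref{thm:main}, with marginal $\rho_A$. Add to $B$ a unit vector $\perp$ orthogonal to it, and put $\Theta=\rho+(I-\rho_A)\otimes[\perp]$. Then $\Theta\succeq0$ and $\Tr_B\Theta=I$, so $X\mapsto\Tr_A[(X^T\otimes I)\Theta]$ is a channel.

Suppose that there is a splitting. Alice sends half of a maximally entangled state, and Bob tests for $\perp$. With probability $1/d$ they obtain $\rho$, so $Q_2\ge E_D(\rho)/d$.

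Suppose that there is none. A use of the channel is the same as a completely positive map, on Alice's side, that contracts her input with her half of a copy of $\Theta$. So the output of any adaptive protocol with $n$ uses is the image of $\Theta^{\otimes n}$ under a separable map. The operator $\Theta$ is itself the image of $R$ under a separable map. By Lemma \ref{lem:key}, the output is not within $1/10$ of a private bit, and $P_2=0$.
\end{proof}

\section{Conclusions and Discussions}
We showed that it is NP-hard to tell a state that is distillable from one copy from a state that yields no secret key at all. Unless P $=$ NP, the partial transpose test therefore has no efficient replacement. The proof relies on a criterion for zero key whose main hypothesis concerns only product vectors.

Several questions remain. First, our result is a lower bound, and we do not determine the exact complexity. Whether distillability is decidable \cite{WCP} is still open. Our distillable instances need only one copy, and an undecidability proof would have to use an unbounded number. Second, the dimension grows in our reduction, so it says nothing about a fixed dimension such as $3\times3$. Third, our additive gap is inverse polynomial, and we do not know whether zero distillable entanglement is hard to tell from a constant amount. Finally, it would be interesting to know whether Theorem \ref{thm:criterion} enlarges the known range of undistillable Werner states.

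\end{document}
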